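\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Four}{Four}
\DeclareMathOperator{\pdeg}{pdeg}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\pH}{{}^{p}\mathcal H}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal A}
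\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

\title{A Siegel--Weil formula for automorphic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Siegel--Weil formula as an isomorphism of $\ell$-adic complexes, for the split symplectic--even orthogonal dual pairs on a curve in odd characteristic. It identifies the theta lift of the constant sheaf with a direct sum of compactified Siegel Eisenstein sheaves. The isomorphism includes the singular terms, and holds throughout the range in which the theta integral converges. The main step is to show that the lift is pure in all ranks, although the theta kernel is not.
\end{abstract}

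\maketitle
\tableofcontents

\section{Introduction}

The \emph{Siegel--Weil formula} \cite{Wei65} says that the theta lift of the constant function is an Eisenstein series. Over function fields it is due to Haris \cite{Har} and, for general classical groups, to Xiong \cite{Xio}.

Both sides have counterparts in the geometric Langlands program. Braverman--Gaitsgory \cite{BG} constructed Eisenstein sheaves, and Lysenko \cite{Lys06,Lys08,Lys11} constructed the theta kernel and the theta lifting functors. This raises the question of whether the formula itself holds at the level of sheaves. The numerical formula does not answer it, because traces of Frobenius see neither extensions nor cancellation between degrees.

We answer the question affirmatively for Lysenko's dual pair, with either member as the source of the lift.

\subsection{Towards a sheaf-theoretic Siegel--Weil formula}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over a finite field $k$ of odd characteristic, with canonical bundle $\Omega$. Fix integers $m,n\ge1$ and a sign $\e$, and put
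\[
(H,G)=\begin{cases}(\SO_{2m},\Sp_{2n})&\text{if }\e=1,\\ (\Sp_{2m},\SO_{2n})&\text{if }\e=-1.\end{cases}
\]
In the second case we assume $n\ge2$. The stack $\Bun_H$ classifies rank $2m$ bundles $F$ with a perfect $\e$-symmetric form valued in $\cO_X$. The stack $\Bun_G$ classifies rank $2n$ bundles $M$ with a perfect $(-\e)$-symmetric form valued in $\Omega$. Orthogonal bundles are oriented. Our formula involves the following objects.
\begin{itemize}
\item Let $\Theta$ be Lysenko's kernel on $\Bun_G\times\Bun_H$, normalized as in \S\ref{ss:schrodinger}. For a quasi-compact open $\cV\subset\Bun_H$, let $\cI_{m,\cV}$ be the compactly supported direct image of $\Theta|_{\Bun_G\times\cV}$ on $\Bun_G$. The \emph{theta lift of the constant sheaf} is
\[
\cI_m:=\varinjlim_{\cV}\cI_{m,\cV}.
\]
\item Let $\Bun_P^\delta$ classify pairs $(M,L)$, where $L\subset M$ is a Lagrangian subbundle with $\delta(L):=n(g-1)-\deg L$ equal to $\delta$. When $\e=-1$ we allow both families of Lagrangians. Let $\Eis^\delta$ be the direct image on $\Bun_G$ of the intersection complex of Drinfeld's compactification $\overline{\Bun}{}_P^{\delta}$. We normalize that complex to be $\Ql$, in degree $0$, on $\Bun_P^\delta$.
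\item Write $\tw{i}=[2i](i)$. For $j\ge2$, the complex
\[
\mathbf Z(j):=\bigoplus_{d\ge0}\RG(\mathrm{Sym}^dX_{\overline k},\Ql)\tw{jd}
\]
has Frobenius trace $\zeta_X(j)$.
\item Put $r=m-\lfloor n/2\rfloor-\frac{1+\e}2$. Let $\kappa=2$ if $\e=1$, and $\kappa=1$ if $\e=-1$. Set
\[
\mathbf B_m:=\big(\mathbf Z(2)\otimes\mathbf Z(4)\otimes\cdots\otimes\mathbf Z(2r)\big)^{\oplus\kappa}\tw{(1-g)\dim H}.
\]
\end{itemize}

The following is our main result. It is proved in \S\ref{ss:main}.

\begin{thm}[Siegel--Weil formula for sheaves]\label{thm:main}
Suppose $m>n+\e$. Over every quasi-compact open substack of $\Bun_G$, the complex $\cI_m$ is bounded above with constructible cohomology, and after base change to $\overline k$ there is an isomorphism
\begin{equation}\label{eq:main}
\cI_m\;\cong\;\mathbf B_m\otimes\bigoplus_{\delta\in\mathbb Z}\Eis^\delta\tw{m\delta}.
\end{equation}
\end{thm}

The inequality $m>n+\e$ is Weil's convergence condition. When it fails, $\cI_m$ is not a bounded above constructible complex (Remark \ref{rem:sharp}). Our second result needs no condition on the ranks.

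\begin{thm}\label{thm:pure}
For all $m$, $n$ and $i$, and over every quasi-compact open substack of $\Bun_G$, the ind-perverse sheaf
\[
\pH^i(\cI_m)=\varinjlim_{\cV}\pH^i(\cI_{m,\cV})
\]
is an increasing union of perverse sheaves that are pure of weight $i$. In particular, over $\overline k$ it is a direct sum of simple perverse sheaves.
\end{thm}

The Decomposition Theorem does not apply to $\cI_m$. The stack $\Bun_H$ is neither separated nor quasi-compact, and in general $\Theta$ is not even the sum of its perverse cohomology sheaves \cite[\S8.3]{Lys11}. Purity appears only after integrating over $\Bun_H$.

\begin{remark}
The isomorphism \eqref{eq:main} is not claimed to be canonical, and the numerical Siegel--Weil formula is an input to its proof. For $m\le n+\e$ we prove Theorem \ref{thm:pure} and Corollary \ref{cor:const}, but not a regularized form of \eqref{eq:main}.
\end{remark}

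\subsection{Applications}

By a \emph{constituent} of a complex we mean a simple subquotient of one of its perverse cohomology sheaves over $\overline k$. Let $\nu\colon\Bun_P^\flat\to\Bun_G$ be the smooth cover defined in \S\ref{ss:negative}.

\begin{cor}\label{cor:const}
If $m>n+\e$, the constituents of $\cI_m$ are exactly the constituents of the complexes $\Eis^\delta$. In particular, they do not depend on $m$. For arbitrary $m$, each constituent of $\nu^*\cI_m$ is a constituent of some $\nu^*\Eis^\delta$.
\end{cor}

The last assertion covers the divergent lift from $\mathrm{SL}_2$ to $\SO_{2n}$, from which Lafforgue--Lysenko \cite{LL} extract the automorphic sheaf of the minimal representation.

\subsection{Related results}

Lysenko \cite{Lys11} determined how theta lifting interacts with Hecke functors. Lafforgue--Lysenko \cite{LL} studied the lift of the constant sheaf when $H=\mathrm{SL}_2$, and asked how divergent theta series and residues of Eisenstein series should be geometrized \cite[\S1.2]{LL}.

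Comparisons of sheaves are also known for \emph{non-singular} Fourier coefficients of unitary groups near the central point, starting with the work of Feng--Yun--Zhang \cite{FYZ}. There the relevant morphism is proper with smooth source, and both properties fail in our setting. We know of no earlier isomorphism between a theta lift and a Siegel Eisenstein series on $\Bun_G$ itself. Kudla's ``geometric Siegel--Weil formula'' is a different statement, about volumes of special cycles.

\subsection{Outline of the strategy}

On a smooth cover of $\Bun_G$, the complex $\cI_m$ is the Fourier transform of $\pi_!\Ql$ for a Hitchin-type morphism
\[
\pi\colon\{t\colon E\to F\}\longrightarrow\{a\colon E\to E^*\},\qquad a=t^*t.
\]

\subsubsection{Stratification} We measure the instability of the pair $(F,t)$ by the isotropic subbundles of $F$ that are orthogonal to the image of $t$. A flag with generic weights at one point removes all strictly semistable objects. Each unstable stratum is then built from the stable locus for a smaller group.

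\subsubsection{Purity} The stable locus is proper over the base. The key point is that it is also \emph{smooth}, provided that $E$ is negative and is allowed to vary: an obstruction to deforming $t$ produces a destabilizing subbundle. Hence every stratum contributes a pure complex.

\subsubsection{Conclusion of the proof} Pure complexes are determined geometrically by their trace functions, as in \cite[\S1.1]{Lau}. We extend this principle to the infinite sums in \eqref{eq:main} and apply the numerical formula.

\subsubsection{Sources of the method} Generic weights are used in the same way by Chaudouard--Laumon \cite{CL}. Halpern-Leistner--Fernandez Herrero \cite{HF} study stratifications and Hitchin morphisms for bundles with a section in great generality. Kinjo \cite{Kin} deduces purity from such stratifications in characteristic zero. For semistable reduction we use \cite{AHH}.

\subsection{Notation and conventions}

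\subsubsection{} The results are unaffected by a finite extension of $k$. We may therefore fix a point $x\in X(k)$ and a square root of $\Omega$. The latter allows us to move the twist by $\Omega$ from one member of the dual pair to the other. We write $S^2_1=\mathrm{Sym}^2$ and $S^2_{-1}=\wedge^2$.

An orientation of an orthogonal bundle is a section of its discriminant double cover. In rank $0$ it is a sign. With this convention, an orientation of $F$ is equivalent to one of $W^\perp/W$, for any isotropic subbundle $W$.

\subsubsection{} Fix a prime $\ell$ invertible in $k$, an isomorphism $\Ql\cong\mathbf C$, and a nontrivial Artin--Schreier sheaf $\cL_\psi$. Functors are derived. Points of a stack over a finite field are counted with weight $1/\#\Aut$.

A constructible, locally bounded above complex $K$ is \emph{pure} if each $\pH^i(K)$ is pure of weight $i$. Purity is preserved by $\tw{j}$ and by extensions. A filtered system $(K_\alpha)$ of mixed complexes is \emph{ind-pure} if, on quasi-compact opens, the image of each $\pH^i(K_\alpha)$ in $\varinjlim\pH^i(K_\alpha)$ is pure of weight $i$. This property depends only on the ind-object, passes to direct summands, and may be checked on a smooth cover.

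\subsubsection{}\label{sss:sun} All our stacks have affine stabilizers. We use the following results of Sun \cite{Sun1} for such stacks of finite type. A proper morphism with finite diagonal carries bounded pure complexes to bounded pure complexes. A bounded pure complex becomes a direct sum of shifted simple perverse sheaves over $\overline k$.

The second result extends to bounded above $K$. Indeed, splitting each ${}^p\tau^{\ge i}K$ gives maps $K\to\pH^i(K)[-i]$, and their product is an isomorphism.

\section{The theta kernel and the Hitchin space}

In this section we express $\cI_m$ in terms of the direct image of a constant sheaf.

\subsection{The Hitchin fibration}

Call a rank $n$ bundle $E$ \emph{negative} if every nonzero subbundle of $E\otimes\Omega$ has slope less than $-1$. Negative bundles form an open substack $\Bun_n^\flat\subset\Bun_n$.

\begin{defn}
The \emph{Hitchin base} $\cA$ classifies pairs $(E,a)$ with $E\in\Bun_n^\flat$ and $a\in H^0(X,S^2_\e E^*)$. The \emph{Hitchin space} $\cM$ classifies triples $(E,F,t)$ with $E\in\Bun_n^\flat$, $F\in\Bun_H$ and $t\in\Hom(E,F)$. The \emph{Hitchin fibration} $\pi\colon\cM\to\cA$ sends $(E,F,t)$ to $(E,t^*t)$.
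\end{defn}

No condition is imposed on the rank of $t$ or of $a$. We write $\pi_\cV$ for the restriction of $\pi$ to the locus $F\in\cV$.

\subsection{Negative Lagrangians}\label{ss:negative}

A Lagrangian $L\subset M$ determines an extension class $e\in H^1(X,S^2_\e L\otimes\Omega^{-1})$. Put $E=L\otimes\Omega^{-1}$, so that Serre duality pairs $e$ with $H^0(X,S^2_\e E^*)$. Let $\Bun_P^\flat$ be the stack of pairs $(M,L)$ for which $E$ is negative.

On this stack $\Hom(L^*\otimes\Omega,L)=0$, by comparing slopes. Hence $\cA$ is a vector bundle over $\Bun_n^\flat$, and $\Bun_P^\flat$ is its dual. When $\e=-1$ it is two copies of the dual, one for each family.

\begin{lemma}\label{lem:cover}
The map $\nu\colon\Bun_P^\flat\to\Bun_G$ is smooth. It is surjective on $k'$-points for every finite extension $k'/k$.
\end{lemma}

\begin{proof}
The obstruction space $H^1(X,S^2_\e L^*\otimes\Omega)$ is dual to $H^0(X,S^2_\e L)\subset\Hom(L^*,L)=0$. This proves smoothness.

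Let $M\in\Bun_G(k')$. It is generically split, by Lang's theorem and the Hasse principle. Each component of the Lagrangian Grassmannian of its generic fiber is therefore rational, and satisfies weak approximation.

Only finitely many nonzero subbundles $N\subset M$ over $k'$ have slope at least $-1$. At a closed point $y$, the Lagrangians in $M_y$ containing a given nonzero vector form a proportion $O(1/\#k'(y))$ of all Lagrangians. So if $y$ has large degree, some Lagrangian $\Lambda\subset M_y$ contains none of the $N_y$. Choose $L$ with $L_y=\Lambda$. The maximal destabilizing subbundle of $L$ is defined over $k'$, so its slope is less than $-1$.
\end{proof}

\subsection{The Schr\"odinger model}\label{ss:schrodinger}

We need only one property of $\Theta$, namely its Schr\"odinger model; see \cite{Lys06}, \cite[\S3]{Lys08} and \cite{LL}. Let
\[
p\colon\Bun_P^\flat\times_{\Bun_n^\flat}\cM\to\Bun_P^\flat\times\Bun_H
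\]
be the map that forgets $t$. After a finite extension of $k$, and with a suitable normalization of the shift and twist,
\begin{equation}\label{eq:schrodinger}
(\nu\times\mathrm{id})^*\Theta\cong p_!\,\cL_\psi\big(\langle e,t^*t\rangle\big)\tw{m\delta(L)}.
\end{equation}
Over a field with $Q$ elements, the trace function of $\Theta$ is thus the classical theta function
\[
\theta(M,F)=Q^{-m\delta(L)}\sum_{t\in\Hom(E,F)}\psi(\langle e,t^*t\rangle).
\]

Let $\Four$ be the Fourier transform from $\cA$ to $\Bun_P^\flat$, taken without any shift. It is perverse exact up to a shift, and it preserves purity \cite[\S1.3]{Lau}. By \eqref{eq:schrodinger} and base change, we have
\begin{equation}\label{eq:four}
\nu^*\cI_{m,\cV}\cong\Four(\pi_{\cV!}\Ql)\tw{m\delta(L)},
\end{equation}
compatibly with enlarging $\cV$.

\section{Stratification of the Hitchin space}

In this section we add a flag to $\cM$ and stratify the resulting stack. In \S\ref{ss:filtered} and \S\ref{ss:destab} we work over an algebraically closed extension of $k$.

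\subsection{Filtered bundles}\label{ss:filtered}

Fix a set $\xi=\{\xi_1,\dots,\xi_m\}$ of positive real numbers such that $\sum\xi_i<1/4$ and $1,\xi_1,\dots,\xi_m$ are linearly independent over $\mathbf Q$.

A \emph{filtered bundle} is a vector bundle $N$ with a decreasing real filtration $N_x^{\ge\lambda}$ of its fiber at $x$, whose jumps are one-dimensional and occur at elements of $\pm\xi$. The jumps are its \emph{weights}. Put
\[
\pdeg N=\deg N+(\text{sum of the weights of }N).
\]
The sum of the weights lies in $(-1/4,1/4)$. Subbundles, quotient bundles and duals inherit filtrations. The function $\pdeg$ is additive in exact sequences and changes sign under duality.

If a filtered map $N\to N'$ is generically an isomorphism, then
\begin{equation}\label{eq:monotone}
\pdeg N\le\pdeg N'.
\end{equation}
Indeed, if the map is an isomorphism of bundles then the weights can only increase, and otherwise $\deg N'\ge\deg N+1$.

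Call $N$ \emph{positive} if all its nonzero quotient bundles have $\pdeg>0$. Call it \emph{non-positive} if all its subbundles have $\pdeg\le0$. Applying \eqref{eq:monotone} to the coimage and the saturated image of a map shows that
\begin{equation}\label{eq:nomaps}
\text{every filtered map from a positive bundle to a non-positive bundle is zero.}
\end{equation}

Let $\cM^\xi\to\cM$ be the flag bundle classifying self-dual filtrations of $F_x$ with weights $\pm\xi$. Self-dual means that $(F_x^{\ge\lambda})^\perp=F_x^{>-\lambda}$. We define $\cM^{\xi'}$ in the same way for any subset $\xi'\subset\xi$, possibly empty, using bundles $F$ of rank $2\#\xi'$.

\subsection{The destabilizing subbundle}\label{ss:destab}

Fix a geometric point of $\cM^\xi$, and write $t^\perp=\ker(t^*\colon F\to E^*)$.

\begin{defn}
A subbundle $W\subset F$ is \emph{admissible} if it is isotropic and contained in $t^\perp$. The \emph{instability} of the point is the maximum of $\pdeg W$ over all admissible $W$, including $W=0$. The point is \emph{stable} if its instability is $0$.
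\end{defn}

The set $J$ of weights of an isotropic $W$ satisfies $J\cap-J=\emptyset$, because vectors of opposite weights pair nontrivially. By linear independence, $\pdeg W\ne0$ whenever $W\neq0$. At a stable point, every nonzero admissible subbundle therefore has $\pdeg W<0$.

If $W$ is admissible, then $t$ lands in $W^\perp$ and induces $t_0\colon E\to F_0:=W^\perp/W$. We call $(E,F_0,t_0)$ the \emph{reduction} along $W$. It is a point of $\cM^{\xi_J}$, where $\xi_J=\xi\smallsetminus(J\cup-J)$, and it has the same image in $\cA$.

\begin{lemma}\label{lem:destab}
There is a unique admissible $W$ of maximal $\pdeg$, and $t^\perp/W$ is non-positive. It is the only admissible subbundle that is positive and has stable reduction.
\end{lemma}

\begin{proof}
For subbundles $N,N'\subset t^\perp$, let $N''$ be the saturation of $N+N'$. Applying \eqref{eq:monotone} to $N/(N\cap N')\to N''/N'$ gives
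\[
\pdeg N+\pdeg N'\le\pdeg(N\cap N')+\pdeg N''.
\]
Hence the subbundles of $t^\perp$ of maximal $\pdeg$, isotropic or not, are closed under intersection. Let $W$ be the smallest of them. Then $W$ is positive and $t^\perp/W$ is non-positive. The form defines a filtered map $W\to W^*$, which vanishes by \eqref{eq:nomaps}. So $W$ is admissible.

Admissible subbundles of the reduction along $W$ correspond to admissible $W'\supset W$. The reduction is therefore stable. An admissible $W'$ of maximal $\pdeg$ contains $W$ and has $\pdeg(W'/W)=0$, so it equals $W$.

Finally, let $W'$ be admissible and positive, with stable reduction. By \eqref{eq:nomaps}, the map $W'\to t^\perp/W$ vanishes, so $W'\subset W$. Then $W/W'$ is admissible in the reduction along $W'$ and has $\pdeg\ge0$. Hence it is zero.
\end{proof}

\subsection{The strata}

A \emph{type} is a pair $\tau=(d,J)$, with $d\in\mathbb Z$ and $J\subset\pm\xi$ nonempty, such that $J\cap-J=\emptyset$ and
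\[
c(\tau):=d+\sum_{\lambda\in J}\lambda>0.
\]
Then $d\ge0$, the number $c(\tau)$ determines $\tau$, and only finitely many types have $c(\tau)$ below a given bound.

Let $\cS_\tau$ classify points of $\cM^\xi$ together with an admissible subbundle $W$ of degree $d$, subject to the following conditions. The fiber $W_x$ has constant relative position to the flag, with weights $J$. At every geometric point, $W$ is positive and has stable reduction. Write $\cM^{\xi,\le c}$ for the locus of instability at most $c$.

Recall that a \emph{$\Theta$-stratum} of a stack $\mathcal X$ is a union of connected components of $\mathrm{Map}([\mathbf A^1/\mathbf G_m],\mathcal X)$ on which evaluation at $1$ is a closed immersion \cite[\S6]{AHH}. This use of the letter $\Theta$ is unrelated to the theta kernel.

\begin{prop}\label{prop:strata}\hfill
\begin{enumerate}
\item The locus $\cM^{\xi,\le c}$ is open in $\cM^\xi$ and of finite type over $\cA$.
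\item The map $\cS_\tau\to\cM^{\xi,\le c(\tau)}$ is a closed immersion. Its image is the locus of instability exactly $c(\tau)$.
\item After base change to a noetherian $\cA$-scheme, $\cS_\tau$ is a $\Theta$-stratum of $\cM^{\xi,\le c(\tau)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cQ_\tau\to\cM^\xi$ be the closed substack of the relative Quot scheme classifying isotropic subsheaves $W\subset F$ of rank $\#J$ and degree $d$ such that $t^*W=0$ and
\[
\operatorname{rank}\big(W_x\to F_x/F_x^{\ge\lambda}\big)\le\#\{\mu\in J:\mu<\lambda\}\qquad\text{for all }\lambda.
\]
It is proper over $\cM^\xi$. At each of its geometric points, the saturation of $W$ is admissible and has $\pdeg\ge c(\tau)$. Equality holds exactly when $W$ is saturated with weights $J$.

The locus of instability greater than $c$ is thus the union of the images of the $\cQ_\tau$ with $c(\tau)>c$. This union is locally finite, and so it is closed. If $\mu_{\max}(F)>\max(0,\mu_{\max}(E^*))$, the maximal destabilizing subbundle of the vector bundle $F$ is admissible. So $\mu_{\max}(F)$ is bounded on $\cM^{\xi,\le c}$ when $E$ varies in a bounded family. This proves (1).

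By Lemma \ref{lem:destab}, the restriction of $\cQ_\tau$ to $\cM^{\xi,\le c(\tau)}$ is $\cS_\tau$, and its geometric fibers have at most one point. A tangent vector to such a fiber is a map $W\to F/W$. The equation $t^*W=0$ forces it to land in $t^\perp/W$, and the rank conditions force it to be filtered. It vanishes by \eqref{eq:nomaps}. The map in (2) is therefore a proper monomorphism, which proves (2).

For (3), the pair $(E,a)$ is fixed by the base. By the Rees construction, a map from $[\mathbf A^1/\mathbf G_m]$ to $\cM^\xi$ is a point together with a self-dual $\mathbb Z$-filtration $F_{\ge i}$ by subbundles, such that $t(E)\subset F_{\ge0}$ and the relative position to the flag is locally constant. Consider the locus where the jumps lie in $\{1,0,-1\}$ and $W=F_{\ge1}$ has degree $d$ and weights $J$. It is open and closed.

A map in this locus lands in $\cM^{\xi,\le c(\tau)}$ if and only if its value $(W\oplus F_0\oplus W^*,t_0)$ at $0$ does. By Lemma \ref{lem:destab}, this holds if and only if $W$ is positive and $(F_0,t_0)$ is stable. These are the conditions defining $\cS_\tau$.
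\end{proof}

\section{The purity theorem}

In this section we prove Theorem \ref{thm:pure}. We then estimate the contribution of the deep strata in the convergent range.

\subsection{The stable locus}

Write $\pi^{\mathrm{st}}_\xi\colon\cM^{\xi,\mathrm{st}}\to\cA$ for the Hitchin fibration on $\cM^{\xi,\le0}$.

\begin{prop}\label{prop:stable}
The stack $\cM^{\xi,\mathrm{st}}$ is smooth over $k$, and $\pi^{\mathrm{st}}_\xi$ is proper with finite diagonal. Consequently $\pi^{\mathrm{st}}_{\xi!}\Ql$ is pure and locally bounded.
\end{prop}

\begin{proof}
\emph{Smoothness.} Deformations of $(E,t)$ relative to $\Bun_H$ are governed by the complex $[\mathcal End(E)\to\mathcal Hom(E,F)]$. By Serre duality, the obstruction space is dual to
\[
\{s\in\Hom(F,E\otimes\Omega):st=0\}.
\]
Suppose that such an $s$ is nonzero. The image of $s^*\colon(E\otimes\Omega)^*\to F$ lies in $t^\perp$. It has degree at least $1$ because $E$ is negative, so its saturation has $\pdeg>0$. But $t^\perp$ is non-positive at a stable point, by Lemma \ref{lem:destab}. Hence the obstruction space vanishes. Since $\Bun_H$ and $\cM^\xi\to\cM$ are smooth, so is $\cM^{\xi,\mathrm{st}}$.

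For the remaining steps, let $R$ be a discrete valuation ring with uniformizer $\varpi$ and fraction field $K$. Fix $(E,a)\in\cA(R)$.

\emph{Separatedness.} Let $(F,t)$ and $(F',t')$ be stable $R$-points over $(E,a)$, and let $\phi$ be an isomorphism between them over $K$. Take the least $j\ge0$ for which $u=\varpi^j\phi$ extends to $X_R$. If $j=0$, then $u$ is an isometry, and it preserves the flag, the orientation and $t$.

Suppose that $j>0$. The reduction $\bar u$ modulo $\varpi$ is a nonzero filtered map, and
\[
u^*u=\varpi^{2j},\qquad uu^*=\varpi^{2j},\qquad t'^*u=\varpi^jt^*,\qquad t^*u^*=\varpi^jt'^*.
\]
So the saturated images $W'$ of $\bar u$ and $W$ of $\bar u^*$ are nonzero and admissible. The kernel of $\bar u$ is $W^\perp$. Thus $\bar u$ induces a filtered generic isomorphism $W^*\to W'$, and \eqref{eq:monotone} gives $\pdeg W+\pdeg W'\ge0$. This contradicts stability. The diagonal of $\pi^{\mathrm{st}}_\xi$ is therefore proper. It is also affine, so it is finite.

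\emph{Existence of a limit.} Let $(F_K,t_K)$ be a stable $K$-point over $(E,a)$. Let $\eta$ be the generic point of the special fiber of $X_R$. The form is integral on $t_K(E_\eta)$, because $a$ extends over $R$. This module therefore lies in a maximal integral $\cO_\eta$-lattice $\Lambda$ in the generic fiber of $F_K$.

We claim that $\varpi\Lambda^\vee\subset\Lambda$. Otherwise, take $v\in\Lambda^\vee$ for which the least $j$ with $\varpi^jv\in\Lambda$ is at least $2$. Then $\Lambda+\cO_\eta\varpi^{j-1}v$ is a larger integral lattice, a contradiction.

Adjoin $\sqrt\varpi$ to $R$. The lattice $\Lambda+\sqrt\varpi\Lambda^\vee$ equals its dual $\Lambda^\vee\cap\varpi^{-1/2}\Lambda$, as one sees in a basis adapted to $\Lambda\subset\Lambda^\vee$. Together with $F_K$ it defines a reflexive sheaf $F$ on the regular surface $X_R$, and such a sheaf is a vector bundle. The form is perfect in codimension one, and hence everywhere. The map $t_K$ and the orientation extend by normality, and the flag extends by properness. We obtain an $R$-point of $\cM^\xi$.

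\emph{Existence of a stable limit.} We use Langton's algorithm in the form of \cite[Theorem 6.3]{AHH}. Consider a quasi-separated stack with affine stabilizers, locally of finite type over a noetherian base, and an $R$-point whose generic fiber avoids a given $\Theta$-stratum. The theorem says that, after an extension of discrete valuation rings, there is an $R$-point with the same generic fiber that avoids the stratum.

By Proposition \ref{prop:strata}, each application of this result strictly lowers the instability of the special fiber. After finitely many steps the special fiber is stable. Thus $\pi^{\mathrm{st}}_\xi$ is proper. The last assertion follows from \S\ref{sss:sun}.
\end{proof}

\subsection{The unstable strata}

Fix a type $\tau=(d,J)$ and put $b=\#J$. Let $\cN_\tau$ be the stack of positive filtered bundles of degree $d$ with weights $J$. It is of finite type, and it is open in a flag bundle over the stack $\Bun_b^d$ of bundles of rank $b$ and degree $d$.

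\begin{lemma}\label{lem:N}
The complex $\RG_c(\cN_{\tau,\overline k},\Ql)$ is pure.
\end{lemma}

\begin{proof}
After adding $1/4$ to all weights, filtered bundles are parabolic bundles in the sense of \cite{MS}. The stack $\cN_\tau$ is a finite union of parabolic Harder--Narasimhan strata. Each stratum is an iterated vector bundle stack over a product of stacks of semistable parabolic bundles.

By linear independence of the weights, a proper nonzero subbundle never has the same slope as the ambient bundle. So semistability coincides with stability. Each semistable stack is then a $\mathbf G_m$-gerbe over a smooth projective variety, by the construction of \cite{MS}, which applies in every genus. The compactly supported cohomology of such a gerbe is pure, and purity is preserved by extensions.
\end{proof}

\begin{prop}\label{prop:unstable}
The direct image of $\Ql$ along $\pi_\tau\colon\cS_\tau\to\cA$ is
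\begin{equation}\label{eq:stratum}
\pi_{\tau!}\Ql\cong\RG_c(\cN_{\tau,\overline k},\Ql)\otimes\pi^{\mathrm{st}}_{\xi_J!}\Ql\,\tw{-e_\tau},
\end{equation}
where
\begin{equation}\label{eq:e}
e_\tau=-(2m-b-n-\e)\,d+C(J,\deg E)
\end{equation}
for an integer $C(J,\deg E)$ independent of $d$. In particular, $\pi_{\tau!}\Ql$ is pure.
\end{prop}

\begin{proof}
Consider the map
\[
\rho\colon\cS_\tau\to\cN_\tau\times\cM^{\xi_J,\mathrm{st}}
\]
that records $W$ and the reduction along $W$. A point of the source is recovered from its image in three steps.
\begin{enumerate}
\item Choose $F$ with $W\subset F$ and $W^\perp/W=F_0$. The unipotent radical of the stabilizer of $W$ has graded pieces $F_0\otimes W$ and $S^2_{-\e}W$. So this step is a tower of two torsors under vector bundle stacks, of total relative dimension $-\chi(F_0\otimes W)-\chi(S^2_{-\e}W)$.
\item Lift $t_0$ to $t\colon E\to W^\perp$. All quotient bundles of $W$ have degree at least $0$, and $E$ is negative, so $\mathrm{Ext}^1(E,W)=\Hom(W,E\otimes\Omega)^*=0$. The lifts form an affine space of dimension $\chi(E^*\otimes W)$.
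\item Choose a self-dual filtration of $F_x$ inducing the given filtrations of $W_x$ and $F_{0,x}$. These form an affine space whose dimension depends only on $J$. It is a Bia{\l}ynicki-Birula fiber in the flag variety, for a cocharacter defining the stabilizer of $W_x$.
\end{enumerate}
Hence $\rho$ is smooth and $\rho_!\Ql\cong\Ql\tw{-e_\tau}$, where $e_\tau$ is its relative dimension. The bundles $F_0\otimes W$, $S^2_{-\e}W$ and $E^*\otimes W$ have degrees $(2m-2b)d$, $(b-\e)d$ and $nd-b\deg E$. This gives \eqref{eq:e}.

The K\"unneth formula now gives \eqref{eq:stratum}. Purity follows from Lemma \ref{lem:N} and from Proposition \ref{prop:stable} applied to $\xi_J$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pure}}\label{ss:proofpure}

Let $K_c$ be the compactly supported direct image of $\Ql$ along $\cM^{\xi,\le c}\to\cA$. By Proposition \ref{prop:strata}, it is an iterated extension of $\pi^{\mathrm{st}}_{\xi!}\Ql$ and the $\pi_{\tau!}\Ql$ with $c(\tau)\le c$. So $K_c$ is pure, by Propositions \ref{prop:stable} and \ref{prop:unstable}. The connecting maps on perverse cohomology vanish because their sources and targets have different weights. In particular, the constituents of the system $(K_c)$ are exactly those of the individual strata.

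Let $\mathrm{Fl}$ be the variety of self-dual flags in the standard representation of $H$. When $\e=1$, its two components are distinguished by the orientation. The cohomology of each component is generated by Chern classes of the graded lines. By Leray--Hirsch, the direct image of $\Ql$ along $\cM^\xi\to\cM$ is the constant complex $H^*(\mathrm{Fl}_{\overline k})$.

Over a quasi-compact open of $\Bun_n^\flat$, the loci $\cM^{\xi,\le c}$ and the loci $F\in\cV$ are two exhaustions of $\cM^\xi$ by quasi-compact opens. Hence there is an isomorphism of ind-objects
\begin{equation}\label{eq:ind}
(K_c)_c\cong(\pi_{\cV!}\Ql)_\cV\otimes H^*(\mathrm{Fl}_{\overline k}).
\end{equation}
So the system $(\pi_{\cV!}\Ql)$ is ind-pure. By \eqref{eq:four} the same holds for $(\nu^*\cI_{m,\cV})$, and by Lemma \ref{lem:cover} it holds for $(\cI_{m,\cV})$. Semisimplicity over $\overline k$ follows from \S\ref{sss:sun}. \qed

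\begin{remark}\label{rem:sharp}
If $m\le n+\e$, then $e_\tau$ is bounded below on the types with $b=m$. Infinitely many of these strata are nonempty. They give $\cI_m$ infinitely many constituents, counted with multiplicity, in degrees above a fixed bound. So the hypothesis of Theorem \ref{thm:main} is necessary for its first assertion.
\end{remark}

\subsection{The convergent range}

We need a way to compare traces on unbounded complexes that requires no bounds on Betti numbers.

\begin{defn}
Let $V$ be a graded vector space with a Frobenius action. Assume that for each $\rho>0$ only finitely many eigenvalues, counted with multiplicity, have absolute value greater than $\rho$. Let $n_\alpha$ be the multiplicity of $\alpha$ in even degrees minus its multiplicity in odd degrees. We say that $V$ \emph{expands} a sequence $(s_j)_{j\ge1}$ if, for every $\rho>0$,
\[
s_j=\sum_{|\alpha|>\rho}n_\alpha\alpha^j+O(\rho^j).
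\]
\end{defn}

The sequence determines the integers $n_\alpha$, through the poles of the meromorphic function $\sum s_jT^j$.

From now on, $k'$ is a finite extension of $k$, $k'_j$ is its extension of degree $j$, and $Q=\#k'_j$. The letter $C$ denotes positive constants that do not depend on $j$, $d$ or $\delta$. Siegel's mass formula for $\mathrm{GL}_b$ gives
\begin{equation}\label{eq:GLmass}
\#\Bun_b^d(k'_j)=Q^{(b^2-1)(g-1)}\,\frac{\#\mathrm{Jac}_X(k'_j)}{Q-1}\prod_{i=2}^b\zeta(i)\le CQ^C.
\end{equation}
Here and below, $\zeta$ is the zeta function of $X$ over $k'_j$.

\begin{prop}\label{prop:thetaexp}
Suppose $m>n+\e$. Then $\cI_m$ is constructible, locally bounded above, and pure. Its stalk at $M\in\Bun_G(k')$ expands the sequence
\[
I_j(M):=\sum_{F\in\Bun_H(k'_j)}\frac{\theta(M,F)}{\#\Aut F}.
\]
\end{prop}

\begin{proof}
Let $E$ vary in a quasi-compact open of $\Bun_n^\flat$. Since $b\le m$, formula \eqref{eq:e} gives $e_\tau\le C-d$. The dimension of $\cN_\tau$ is bounded. The stable loci are finite in number and of finite type. So the fiber $\cS_{\tau,E}$ has dimension at most $C-d$. For fixed $E$ defined over $k'$, the proof of Proposition \ref{prop:unstable} and \eqref{eq:GLmass} also give $\#\cS_{\tau,E}(k'_j)\le CQ^{C-d}$.

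There are at most $3^m$ types with a given $d$, and every $k'_j$-point of $\cM$ lifts to $\cM^\xi$. It follows that, for any $A>0$ and all sufficiently large $\cV$, the stack $\{(F,t):F\notin\cV\}$ over $E$ has dimension less than $-A$ and has $O(Q^{-A})$ points over $k'_j$.

By \eqref{eq:schrodinger} and Lemma \ref{lem:cover}, the dimension bound shows that the system $\cI_{m,\cV}$ stabilizes above any given degree, locally on $\Bun_G$. Together with Theorem \ref{thm:pure}, this proves the first assertion.

Now lift $M$ to $\Bun_P^\flat(k')$, using Lemma \ref{lem:cover}. The stalk of $\cI_{m,\cV}$ at $M$ expands the partial sum of $I_j(M)$ over $F\in\cV$. This is the trace formula for stacks of finite type, in which the sum of the eigenvalues converges absolutely \cite{Sun2}. As $\cV$ grows, the dimension bound controls the omitted eigenvalues, and the point count controls the omitted terms of $I_j(M)$.
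\end{proof}

\section{Eisenstein series and Eisenstein sheaves}

We now turn to the right hand side of \eqref{eq:main}, which we denote by $\cR_m$. Throughout this section $m>n+\e$ and $M\in\Bun_G(k')$. Sums over $L$ run over all Lagrangian subbundles of $M$ defined over $k'_j$.

\subsection{The numerical formula}

The Siegel--Weil formula of \cite{Xio} holds for every Schwartz function when $2m>2n+2\e$. It equates the Siegel Eisenstein series with the theta integral for the invariant probability measure. For the unramified Schwartz function it reads
\begin{equation}\label{eq:SW}
I_j(M)=\#\Bun_H(k'_j)\cdot\sum_LQ^{-m\delta(L)}.
\end{equation}
When $\e=1$, the formula in \cite{Xio} concerns $\mathrm O_{2m}$. The average over $\SO_{2m}$ is the same, because the integrand is invariant under $\mathrm O_{2m}(\cO_v)$ at every place $v$.

The Tamagawa number of $H$ is $\kappa$ \cite{Wei82}. Equivalently,
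\begin{equation}\label{eq:mass}
\#\Bun_H(k'_j)=\kappa\,Q^{(g-1)\dim H}\,\zeta(m)^{\frac{1+\e}2}\prod_{i=1}^{m-\frac{1+\e}2}\zeta(2i).
\end{equation}

\subsection{Traces of Eisenstein sheaves}

The map $\overline{\Bun}{}_P^\delta\to\Bun_G$ is representable and proper \cite{BG}. For $\SO_{2n}$ the compactification is defined, as usual, by passing to $\mathrm{GSpin}_{2n}$. Hence $\Eis^\delta$ is pure and locally bounded. It vanishes on any given quasi-compact open when $\delta\ll0$.

A point of the compactification over $M$ is a Lagrangian $L$ together with an effective defect divisor. The stalks of the intersection complex are computed in \cite[\S7]{BFGM}; see \cite[\S4]{Sak} for the resulting functions. The trace is a product of local factors, and the generating series of the factor at a closed point $v$ is
\[
\prod\big(1-(Q^hT^\lambda)^{\deg v}\big)^{-1},\qquad h=\frac{\lambda(n+\e)}2-1-s.
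\]
Here $T$ records the contribution of the defect to $\delta$. The product runs over the irreducible summands of the dual nilradical under the principal $\mathrm{SL}_2$ of the dual Levi $\mathrm{GL}_n$. A summand has dimension $2s+1$ and central degree $\lambda$.

The dual nilradical is $\mathrm{std}\oplus\wedge^2\mathrm{std}$ if $\e=1$, and $\wedge^2\mathrm{std}$ if $\e=-1$. The summand $\mathrm{std}$ has $(\lambda,s)=(1,\frac{n-1}2)$. The summands of $\wedge^2\mathrm{std}$ have $(\lambda,s)=(2,n-2i)$ for $1\le i\le\lfloor n/2\rfloor$. Writing $\zeta(z)=Z(Q^{-z})$, we obtain
\begin{equation}\label{eq:eistrace}
\sum_\delta\Tr(\Fr^j,\Eis^\delta_M)\,T^\delta
=Z(T)^{\frac{1+\e}2}\prod_{i=1}^{\lfloor n/2\rfloor}Z(Q^{2i-1+\e}T^2)\cdot\sum_LT^{\delta(L)}.
\end{equation}

\begin{prop}\label{prop:eisexp}
The complex $\cR_m$ is constructible, locally bounded above, and pure. Its stalk at $M$ expands the sequence $I_j(M)$.
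\end{prop}

\begin{proof}
The stack $\Bun_P^\delta$ consists of one or two copies of a vector bundle stack over a component of $\Bun_n$. Its relative dimension is
\[
-\chi(S^2_\e L\otimes\Omega^{-1})=(n+\e)\delta+\text{constant}.
\]
Over a quasi-compact open of $\Bun_G$, both $\overline{\Bun}{}_P^\delta$ and its fibers therefore have dimension at most $(n+\e)\delta+C$. So $\Eis^\delta\tw{m\delta}$ lies in perverse degrees at most $C-2(m-n-\e)\delta$. These bounds tend to $-\infty$, which proves the first assertion.

The same description and \eqref{eq:GLmass} give
\[
\#\{L:\delta(L)=\delta\}\le\#\Aut(M)(k'_j)\cdot\#\Bun_P^\delta(k'_j)\le CQ^{C+(n+\e)\delta}.
\]
Hence the value of \eqref{eq:eistrace} at $T=Q^{-m+1/2}$ is at most $CQ^C$. Its coefficients are nonnegative. So at $T=Q^{-m}$, the terms with $\delta>\delta_0$ sum to at most $CQ^{C-\delta_0/2}$. It follows that the stalk of $\bigoplus_\delta\Eis^\delta\tw{m\delta}$ expands the values of \eqref{eq:eistrace} at $T=Q^{-m}$, namely
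\[
\zeta(m)^{\frac{1+\e}2}\prod_{i=r+1}^{m-\frac{1+\e}2}\zeta(2i)\cdot\sum_LQ^{-m\delta(L)}.
\]

The eigenvalues on $\mathbf B_m$ are absolutely summable, with trace $\kappa Q^{(g-1)\dim H}\prod_{i=1}^r\zeta(2i)$. Multiplying, and applying \eqref{eq:mass} and then \eqref{eq:SW}, we obtain $I_j(M)$.
\end{proof}

\section{The main results}

\subsection{Comparison of pure complexes}

For bounded complexes, the following is a standard consequence of the Chebotarev theorem.

\begin{lemma}\label{lem:compare}
Let $K$ and $K'$ be pure, bounded above complexes on an algebraic space $Y$ of finite type over $k$. Suppose that, at every point of $Y$ over a finite field, their stalks expand a common sequence. Then $\pH^i(K)$ and $\pH^i(K')$ have the same class in the Grothendieck group of $Y$, for every $i$.
\end{lemma}

\begin{proof}
Suppose not, and let $w$ be the largest index at which the classes differ. Write the difference as $\sum_an_a[P_a]$, with $n_a\neq0$ and with the $P_a$ distinct simple perverse sheaves of weight $w$. Among their supports choose one, $S$, of maximal dimension $s$. There is a dense smooth open subscheme $S^\circ\subset S$ with the following properties.
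\begin{itemize}
\item Each $P_a$ with support $S$ restricts to $\cL_a[s]$, where the $\cL_a$ are distinct irreducible local systems of weight $w-s$. The other $P_a$ vanish on $S^\circ$.
\item The stalks of ${}^p\tau^{<w}K$ and ${}^p\tau^{<w}K'$ on $S^\circ$ lie in degrees less than $w-s$, and so have weights less than $w-s$.
\end{itemize}
For the second property, note that these truncations have only finitely many nonzero cohomology sheaves in degrees at least $w-s$, each supported in dimension less than $s$.

The bounded complexes ${}^p\tau^{>w}K$ and ${}^p\tau^{>w}K'$ have the same class. By hypothesis, each Frobenius eigenvalue has the same signed multiplicity in the stalks of $K$ and $K'$. Comparing the eigenvalues of weight $w-s$ shows that $\sum_an_a\Tr(\Fr_y,\cL_a)=0$ at every point $y$ of $S^\circ$ over a finite field. This contradicts the Chebotarev theorem and the linear independence of irreducible characters.
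\end{proof}

\subsection{The Siegel--Weil formula for sheaves}\label{ss:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion is part of Proposition \ref{prop:thetaexp}. Let $U\subset\Bun_G$ be a quasi-compact open. Adding a level structure along a sufficiently large divisor gives a torsor $Y\to U$ under a connected group, where $Y$ is an algebraic space of finite type. Shifted pullback to $Y$ is exact and fully faithful on perverse sheaves.

By Propositions \ref{prop:thetaexp} and \ref{prop:eisexp}, the pullbacks of $\cI_m$ and $\cR_m$ satisfy the hypotheses of Lemma \ref{lem:compare}. Their perverse cohomology sheaves therefore have the same classes. These sheaves are pure, so they are semisimple over $\overline k$, and hence isomorphic over $\overline k$. Full faithfulness gives $\pH^i(\cI_m)\cong\pH^i(\cR_m)$ on $U_{\overline k}$ for all $i$.

By \S\ref{sss:sun}, each of the two complexes on $U_{\overline k}$ is the direct sum of its shifted perverse cohomology sheaves. This proves \eqref{eq:main}.
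\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:const}]
For $m>n+\e$ the claim follows from Theorem \ref{thm:main}, since $\mathbf B_m\ne0$.

Let $m$ be arbitrary. By \eqref{eq:four}, \eqref{eq:stratum} and \eqref{eq:ind}, each constituent of $\nu^*\cI_m$ is a constituent of $\Four(\pi^{\mathrm{st}}_{\xi'!}\Ql)$ for some $\xi'\subset\xi$.

Choose $m'>\max(m,n+\e)$, and enlarge $\xi$ to a set $\xi''$ of $m'$ weights as in \S\ref{ss:filtered}. Consider a type $\tau=(d,\xi''\smallsetminus\xi')$ with $d$ large. The stack $\cN_\tau$ contains direct sums of line bundles of positive degree, so it is nonempty and $\RG_c(\cN_{\tau,\overline k},\Ql)\neq0$. By \eqref{eq:stratum} and \S\ref{ss:proofpure}, every constituent of $\Four(\pi^{\mathrm{st}}_{\xi'!}\Ql)$ occurs in $\nu^*\cI_{m'}$. Now apply Theorem \ref{thm:main} to $m'$.
\end{proof}

\end{document}
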